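\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[unicode]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\X}{\widetilde M}
\newcommand{\dd}{{\rm d}}
\newcommand{\E}{\mathcal E}
\newcommand{\Lip}{{\rm Lip}_0}
\newcommand{\Cg}{{\sf C}_g}

\begin{document}
\title[The Faber--Krahn law in negative curvature]{The sharp Faber--Krahn law for large domains in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_0$ be the bottom of the spectrum on the universal cover of an arbitrary closed negatively curved manifold $(M,g)$. We first prove that the least first Dirichlet eigenvalue among open sets of volume $V$ is $\lambda_0+(\Cg+o(1))/\ln^2V$ as $V\to\infty$, and we give a formula for $\Cg$. This constant satisfies $0<\Cg\leq 4\pi^2\lambda_0$, with equality on the right exactly when $M$ is locally symmetric. We then extend Savo's two-term expansion for large hyperbolic balls to all these spaces. In contrast with constant curvature, the coefficient $\pi^2$ may drop, and balls may fail to be asymptotically optimal. As an application, we extend Sznitman's Wiener sausage asymptotics to variable curvature. The proofs rest on a divergence-free gradient field built from the Martin and Na\"{\i}m kernels at the bottom of the spectrum.
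\end{abstract}

\maketitle

\section{Introduction and main results}

This paper determines how fast the first eigenvalue of a large domain can approach the bottom of the spectrum when the curvature is negative but not constant. Throughout, $(M,g)$ is a closed, connected, smooth Riemannian manifold of dimension $n\geq2$ with negative sectional curvature, $\X$ is its universal cover, and $\Gamma$ is the deck group. For an open set $\Omega\subseteq\X$, of volume $|\Omega|$, let $\Lip(\Omega)$ denote the compactly supported Lipschitz functions on $\Omega$. The \textit{first eigenvalue} and the \textit{Faber--Krahn profile} are
$$\lambda_1(\Omega)=\inf_{f\in\Lip(\Omega)\setminus\{0\}}\frac{\int|\nabla f|^2\,\dd v_g}{\int f^2\,\dd v_g},\qquad \Lambda(V)=\inf_{|\Omega|\leq V}\lambda_1(\Omega).$$
As $V\to\infty$, the profile decreases to $\lambda_0:=\lambda_1(\X)$.

In the hyperbolic space $\mathbb H^n$ the rate is well understood. Savo \cite{Savo} proved that geodesic balls satisfy
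\begin{equation}\label{savo}
\lambda_1(B_r)=\frac{(n-1)^2}{4}+\frac{\pi^2}{r^2}+O(r^{-3})\quad{\rm as}\ r\to\infty,
\end{equation}
and Krist\'aly \cite{Kristaly} obtained further terms by means of hypergeometric functions; see also Borisov and Freitas \cite{BF}. Balls minimize $\lambda_1$ at fixed volume in $\mathbb H^n$, see Chavel \cite{Chavel}, so (\ref{savo}) gives
\begin{equation}\label{hyp-profile}
\Lambda(V)=\frac{(n-1)^2}{4}+\frac{\pi^2(n-1)^2+o(1)}{\ln^2V}.
\end{equation}
Jin \cite{Jin} extended the two-term expansion (\ref{savo}) to a class of asymptotically hyperbolic Einstein manifolds.

In variable curvature there is neither a radial equation nor a symmetrization within $\X$. If the curvature lies in $[-\kappa_1^2,-\kappa^2]$, the comparison theorems of McKean \cite{McKean} and Cheng \cite{Cheng} place $\lambda_0$ between $(n-1)^2\kappa^2/4$ and $(n-1)^2\kappa_1^2/4$. They do not identify the leading term, and so cannot detect the next one. The profile is known for small volumes, where it is governed by the scalar curvature, see Druet \cite{Druet}. At large scales, the closest result is the local limit theorem of Ledrappier and Lim \cite{LL} for the heat kernel of $\X$. We are not aware of an earlier counterpart of (\ref{savo}) or (\ref{hyp-profile}) when $M$ is not locally symmetric.

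Our statements use the following objects from \cite{LL}, which are recalled in Section \ref{sec-prelim}: the Martin kernel $k(x,y,\xi)$ and the Na\"{\i}m kernel $\theta_x(\xi,\eta)$ of $\Delta+\lambda_0$, and the equivariant measures $\nu_x$ on $\partial\X$ with $\dd\nu_y=k^2(x,y,\cdot)\,\dd\nu_x$. The measure $\dd m=\dd\nu_x(\xi)\,\dd v_g(x)$ defines a probability measure on the unit tangent bundle $SM=\Gamma\backslash(\X\times\partial\X)$. We write $\langle\cdot,\cdot\rangle_m$ and $\|\cdot\|_m$ for the inner product and norm in $L^2(m)$. Define two vectors in $T_x\X$ by
\begin{equation}\label{def-W}
\begin{split}
q(x,\xi)&=\nabla_y\ln k(x,y,\xi)\big|_{y=x},\\
W(x,\xi)&=\int_{\partial\X\setminus\{\xi\}}\big(q(x,\eta)-q(x,\xi)\big)\,\theta_x(\xi,\eta)\,\dd\nu_x(\eta).
\end{split}
\end{equation}
We shall see that the integral converges and that $W\not\equiv0$. The main result requires no pinching of the curvature and no restriction on the shape of the domains.

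\begin{theorem}\label{thm-FK}
As $V\to\infty$, one has
$$\Lambda(V)=\lambda_0+\frac{\Cg+o(1)}{\ln^2V},\qquad\text{where}\quad \Cg=4\pi^2\,\frac{\langle W,q\rangle_m^2}{\|W\|_m^2}.$$
Moreover,
\begin{equation}\label{rigid}
0<\Cg\leq4\pi^2\lambda_0,
\end{equation}
and $\Cg=4\pi^2\lambda_0$ if and only if $(M,g)$ is locally symmetric.
\end{theorem}

\begin{remark}\rm
(i) The first two terms of the profile therefore decide whether $\X$ is a symmetric space. This may be compared with Ledrappier's theorem \cite{Led} on the equality case of $\lambda_0\leq h^2/4$, where $h$ is the volume entropy. In both situations equality forces the horospheres to have constant mean curvature. Local symmetry then follows from the works of Foulon and Labourie \cite{FL}, Benoist, Foulon and Labourie \cite{BFL}, and Besson, Courtois and Gallot \cite{BCG}.

(ii) The proof provides asymptotically optimal domains. They are obtained by intersecting superlevel sets of a Martin kernel with a cone of geodesics issuing from its pole, see Proposition \ref{prop-upper}.
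\end{remark}

We next consider geodesic balls. Let ${\sf v}(x,\xi)$ be the unit vector at $x$ pointing to $\xi$. Let $\mu$ be the equilibrium state of the potential $-2\langle q,{\sf v}\rangle$ for the geodesic flow, and let $h_*$ be its entropy. Put
$$\sigma=\frac{|\langle W,{\sf v}\rangle_m|}{\|W\|_m}.$$

\begin{theorem}\label{thm-balls}
One has $0<\sigma\leq1$, and the following statements hold.
\begin{enumerate}
\item[(i)] Uniformly in $x\in\X$,
$$\lambda_1(B_r(x))=\lambda_0+\frac{\sigma^2\pi^2}{r^2}+o(r^{-2})\quad as\ r\to\infty.$$
\item[(ii)] One has $\Cg=\pi^2\sigma^2h_*^2$, and
$$\lim_{r\to\infty}\frac{\lambda_1(B_r(x))-\lambda_0}{\Lambda(|B_r(x)|)-\lambda_0}=\frac{h^2}{h_*^2}\geq1.$$
The limit is $1$ if and only if $\mu$ has maximal entropy. There are closed negatively curved surfaces for which it exceeds $1$.
\item[(iii)] If $M$ is locally symmetric, then $\sigma=1$. If $n=2$ and the curvature is not constant, then $\sigma<1$.
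\end{enumerate}
\end{theorem}

\begin{remark}\rm
Two rigidity questions are not settled here. We do not know whether $\sigma=1$ forces local symmetry when $n\geq3$, nor whether $h_*=h$ does. The second is the analogue at $\lambda_0$ of the classical problem of comparing harmonic and Bowen--Margulis measures, see \cite{Led}.
\end{remark}

The lower estimate in Theorem \ref{thm-FK} is stable enough to apply to domains with many small holes. This leads to our last result. Let $\mathbb E^t_x$ be the expectation for the Brownian bridge, with generator $\Delta$, from $x$ to $x$ in time $t$. Let $S^a_t$ be the closed $a$-neighborhood of its trajectory.

\begin{theorem}\label{thm-sausage}
For every $a,\varrho>0$ and $x\in\X$,
$$\lim_{t\to\infty}\frac{\ln^2t}{t}\,\ln\mathbb E^t_x\big[e^{-\varrho|S^a_t|}\big]=-\Cg.$$
\end{theorem}

\begin{remark}\rm
(i) The case of $\mathbb H^n$ is due to Sznitman \cite{Sz}. The Euclidean problem, which has a different scale, was solved by Donsker and Varadhan \cite{DV}.

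(ii) Besides the potential theory of \cite{LL}, we use two classical devices: lower bounds for $\lambda_1$ by test vector fields, in the spirit of Barta and McKean, and correctors from homogenization theory, as in Kipnis and Varadhan \cite{KV}. The field $W$ makes the resulting lower and upper bounds agree. For an arbitrary domain, the logarithm of its own eigenfunction replaces the radial variable.
\end{remark}

Section \ref{sec-prelim} collects the required facts at infinity and proves an equidistribution property of almost minimizing functions. Theorems \ref{thm-FK}, \ref{thm-balls} and \ref{thm-sausage} are proved in Sections \ref{sec-FK}, \ref{sec-balls} and \ref{sec-sausage}.

\section{Preliminaries}\label{sec-prelim}

Integrals over $\X$ are taken with respect to $\dd v_g$ unless another measure is indicated. The letters $c,C$ denote positive constants which may change from line to line.

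\subsection{Geometry of the universal cover}
Fix $o\in\X$, let $D={\rm diam}\,M$, and let $-\kappa^2<0$ be an upper curvature bound. By McKean's theorem, $\lambda_0>0$. For $\xi\in\partial\X$, let $b_\xi$ be the Busemann function with $b_\xi(o)=0$ and $\nabla b_\xi=-{\sf v}(\cdot,\xi)$.

Let $\Phi^\xi_s$ be the flow of ${\sf v}(\cdot,\xi)$, so that $(x,\xi)\mapsto(\Phi_s^\xi x,\xi)$ is the geodesic flow. The differential $\dd\Phi_s^\xi$ depends continuously on $(x,\xi)$. It preserves $\nabla b_\xi$ and its orthogonal complement, and
\begin{equation}\label{contract}
|\dd\Phi^\xi_s(w)|\leq e^{-\kappa s}|w|\qquad{\rm for}\ w\perp\nabla b_\xi,\ s\geq0.
\end{equation}
The Gromov product $(\xi|\eta)_x$ is continuous, and $1$-Lipschitz in $x$. The geodesic $(\xi,\eta)$ passes within a bounded distance of $\Phi^\xi_sx$ for $s=(\xi|\eta)_x$.

Suppose that $f\geq0$ is a first Dirichlet eigenfunction of a smooth bounded open set, extended by zero, with eigenvalue at most $\lambda_0+1$. Then $-\Delta f\leq(\lambda_0+1)f$ weakly on $\X$. Since $\X$ has bounded geometry, the mean value inequality gives
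\begin{equation}\label{meanvalue}
f(x)^2\leq C\int_{B_1(x)}f^2,\qquad x\in\X.
\end{equation}

\subsection{Potential theory at the bottom of the spectrum}
Let $p_t$ be the heat kernel of $\Delta$ on $\X$. The Green function $G(x,y)=\int_0^\infty e^{\lambda_0t}p_t(x,y)\,\dd t$ is finite for $x\neq y$. We use the following results of Ledrappier and Lim \cite{LL}; for the general properties of equilibrium states in (P3) and (P4), see also Paulin, Pollicott and Schapira \cite{PPS}.

\begin{itemize}
\item[(P1)] The limit $k(x,y,\xi)=\lim_{z\to\xi}G(y,z)/G(x,z)$ exists for every $\xi\in\partial\X$. It is continuous, and in $y$ it is a positive solution of $\Delta k=-\lambda_0k$. The field $q$ is H\"older continuous on $SM$. In particular it is bounded, and for some $\alpha>0$,
$$|q(x,\xi)-q(x,\eta)|\leq Ce^{-\alpha(\xi|\eta)_x}.$$
\item[(P2)] For $\xi\neq\eta$, the limit
$$\theta_x(\xi,\eta)=\lim_{y\to\xi,\ z\to\eta}\frac{G(y,z)}{G(y,x)G(x,z)}$$
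exists. It is positive, continuous, and symmetric in $\xi,\eta$.
\item[(P3)] There is a unique $\Gamma$-equivariant family of finite measures $\nu_x$ on $\partial\X$ with $\dd\nu_y=k^2(x,y,\cdot)\,\dd\nu_x$ and $\int_M\nu_x(\partial\X)\,\dd v_g(x)=1$. These measures have full support and no atoms.
\item[(P4)] The potential $\varphi=-2\langle q,{\sf v}\rangle$ has pressure zero. Its unique equilibrium state $\mu$ is ergodic, with entropy $h_*=-\int\varphi\,\dd\mu>0$. A Borel set $A\subset\partial\X$ is $\nu_o$-null if and only if $\X\times A$ is null for the lift of $\mu$.
\item[(P5)] For every $x$, the quantity $t^{3/2}e^{\lambda_0t}p_t(x,x)$ has a finite positive limit as $t\to\infty$.
\end{itemize}

The definitions imply that
\begin{equation}\label{theta-rule}
\theta_y(\xi,\eta)=\frac{\theta_x(\xi,\eta)}{k(x,y,\xi)\,k(x,y,\eta)}.
\end{equation}
By cocompactness, $\theta_x(\xi,\eta)$ lies between two positive constants as long as $x$ stays within a bounded distance of the geodesic $(\xi,\eta)$.

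Set $k_\xi=k(o,\cdot,\xi)$ and $\tau_\xi=-2\ln k_\xi$. Thus $\nabla\tau_\xi=-2q_\xi$, where $q_\xi=q(\cdot,\xi)$. For $f\in\Lip(\X)$ and any $\xi$, integration by parts gives the ground state identity
\begin{equation}\label{ground}
\E(f):=\int\big(|\nabla f|^2-\lambda_0f^2\big)=\int|\nabla f-fq_\xi|^2=\int k_\xi^2\,|\nabla(f/k_\xi)|^2.
\end{equation}

By (P4), $\varphi$ has negative integral for every invariant probability measure. Compactness of the set of these measures shows that the integral of $\varphi$ along any orbit segment of length $s$ is at most $C-cs$. Since $\varphi$ is the derivative of $\tau_\xi$ along $\Phi_s^\xi$, we obtain
\begin{equation}\label{linear}
cs-C\leq\tau_\xi(x)-\tau_\xi(\Phi^\xi_sx)\leq Cs,\qquad s\geq0.
\end{equation}

Fix $\xi$. On $\{b_\xi\geq0\}$, let $P(x)=\Phi^\xi_{b_\xi(x)}x$ be the nearest point projection onto the horoball $\{b_\xi\leq0\}$. It is $1$-Lipschitz, and $|\dd P|\leq e^{-\kappa b_\xi}$ by (\ref{contract}). For $R>0$, consider the cone
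$$\mathcal C_R=\{x:\ b_\xi(x)\geq0,\ d(o,P(x))\leq R\}.$$
The next statement is a form of the usual shadow lemma.

\begin{proposition}\label{prop-cone}
For every $R>0$ there is $C_R\geq 1$ such that
$$C_R^{-1}\leq\int_{\mathcal C_R\cap\{s\leq b_\xi<s+1\}}k_\xi^2\leq C_R,\qquad s\geq0.$$
\end{proposition}

{\it Proof.} Let $O(x)$ be the set of those $\eta\neq\xi$ for which the geodesic $(\xi,\eta)$ meets $B_1(x)$. Full support and cocompactness give $\nu_x(O(x))\asymp1$.

If $x\in\mathcal C_R$ and $\eta\in O(x)$, then $(\xi,\eta)$ passes within a bounded distance of both $x$ and $o$. Hence $k_\xi(x)k_\eta(x)\asymp1$ by (\ref{theta-rule}), and
$$\nu_o(O(x))=\int_{O(x)}k_\eta(x)^{-2}\,\dd\nu_x(\eta)\asymp k_\xi(x)^2.$$
By Fubini's theorem, the integral in the statement is comparable to
$$\int_{\partial\X}\big|\{x\in\mathcal C_R:\ s\leq b_\xi(x)<s+1,\ d(x,(\xi,\eta))<1\}\big|\,\dd\nu_o(\eta).$$
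The integrand is uniformly bounded. It is also bounded below on the nonempty open set of those $\eta$ for which $(\xi,\eta)$ crosses $\{b_\xi=0\}$ inside $B_{R/2}(o)$. Indeed, the set in question then contains a ball of radius $\min\{R,1\}/2$. \hfill$\square$

\subsection{Equivariant fields and equidistribution}
By a \textit{field} we mean a continuous $\Gamma$-equivariant map $(x,\xi)\mapsto Y_\xi(x)\in T_x\X$. All derivatives are taken in $x$. We call $Y$
\begin{itemize}
\item \textit{closed} if each $Y_\xi$ is the gradient of a $C^1$ function on $\X$;
\item \textit{solenoidal} if ${\rm div}(k_\xi^2Y_\xi)=0$ weakly for each $\xi$.
\end{itemize}
For instance, $\nabla b$ and $\nabla\tau$ are closed fields. A \textit{corrector} is a function $\chi\in C(SM)$ which is $C^1$ in $x$ and for which $\nabla\chi$ is a field.

Suppose that ${\rm div}(k_\xi^2Y_\xi)=k_\xi^2\Psi(\cdot,\xi)$ for all $\xi$, with $\Psi\in C(SM)$. Then $\int\Psi\,\dd m=0$. To see this, choose $\vartheta\in C_c^\infty(\X)$ with $\sum_{\gamma\in\Gamma}\vartheta\circ\gamma=1$. The vector field $\overline Y(x)=\int Y_\xi(x)\,\dd\nu_x(\xi)$ is $\Gamma$-invariant, so
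$$\int\Psi\,\dd m=\iint\vartheta\,\Psi\,k_\xi^2\,\dd v_g\,\dd\nu_o=-\int\langle\nabla\vartheta,\overline Y\rangle=0.$$
Applying this to $\chi Y$ gives
\begin{equation}\label{orth}
\langle Y,\nabla\chi\rangle_m=0\qquad\text{for $Y$ solenoidal and $\chi$ a corrector.}
\end{equation}
Applying it to $q$ gives
\begin{equation}\label{q-norm}
{\rm div}(k_\xi^2q_\xi)=k_\xi^2\,(|q_\xi|^2-\lambda_0),\qquad\|q\|_m^2=\lambda_0.
\end{equation}
The last identity is known from \cite{LL}: the family $\nu_x$ minimizes the Rayleigh quotient of Mohsen \cite{Mohsen}.

\begin{proposition}\label{prop-equi}
Let $f_j\in\Lip(\X)$ be bounded in $L^2$, with $\E(f_j)\to0$. For arbitrary $\xi_j\in\partial\X$ and $\Psi\in C(SM)$,
$$\int\Psi(\cdot,\xi_j)f_j^2-\Big(\int\Psi\,\dd m\Big)\int f_j^2\longrightarrow0.$$
\end{proposition}

{\it Proof.} Arguing along subsequences, we may assume that $\|f_j\|_2=1$. We may also assume that the images $m_j$ of $f_j^2\,\dd v_g$ under $x\mapsto\Gamma(x,\xi_j)$ converge to a probability measure $m'$ on $SM$. We must show that $m'=m$.

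Let $Y$ be a field which is smooth in $x$, with continuous divergence. By (\ref{ground}),
$$\int\big({\rm div}\,Y+2\langle q,Y\rangle\big)\,\dd m_j=-2\int f_j\,\langle\nabla f_j-f_jq_{\xi_j},Y_{\xi_j}\rangle\longrightarrow0.$$
Take for $Y$ the sum of the $\Gamma$-translates of $\zeta(\xi)k_\xi(x)^{-2}Y_0(x)$, where $\zeta\in C(\partial\X)$ and $Y_0$ is a smooth compactly supported vector field. The lift $\widetilde m'$ of $m'$ then satisfies
$$\int\zeta(\xi)\,{\rm div}\,Y_0(x)\,k_\xi(x)^{-2}\,\dd\widetilde m'(x,\xi)=0.$$
Thus the projection of $\zeta k^{-2}\widetilde m'$ to $\X$ is a multiple of the volume, for every $\zeta$. It follows that $\dd\widetilde m'=k_\xi(x)^2\,\dd v_g(x)\,\dd\nu'(\xi)$ for a finite measure $\nu'$. Since $\widetilde m'$ is $\Gamma$-invariant, the family $k_\xi(x)^2\,\dd\nu'(\xi)$ is equivariant. The uniqueness in (P3) yields $m'=m$. \hfill$\square$

\section{Proof of Theorem \ref{thm-FK}}\label{sec-FK}

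\subsection{The field $W$}

\begin{proposition}\label{prop-W}
Formula {\rm(\ref{def-W})} defines a field $W$ which is both closed and solenoidal. Moreover, $\langle W,\nabla\tau\rangle_m>0$.
\end{proposition}

{\it Proof.} By (P3) and (\ref{theta-rule}),
\begin{equation}\label{theta-nu}
\theta_y(\xi,\eta)\,\dd\nu_y(\eta)=\frac{k(x,y,\eta)}{k(x,y,\xi)}\,\theta_x(\xi,\eta)\,\dd\nu_x(\eta).
\end{equation}
Fix $(x,\xi)$. Put $x_s=\Phi_s^\xi x$ and $A_j=\{\eta:j\leq(\xi|\eta)_x<j+1\}$ for $j=0,1,\dots$ If $\eta\in A_j$, then $(\xi|\eta)_{x_s}\geq j-s$, so (P1) gives
$$\left|\ln\frac{k(x,x_j,\eta)}{k(x,x_j,\xi)}\right|\leq\int_0^j|q(x_s,\eta)-q(x_s,\xi)|\,\dd s\leq C.$$
Also $\theta_{x_j}(\xi,\eta)\leq C$, because $x_j$ is within a bounded distance of $(\xi,\eta)$. Hence (\ref{theta-nu}) shows that $\int_{A_j}\theta_x(\xi,\eta)\,\dd\nu_x(\eta)\leq C$.

By (P1) again, the contribution of $A_j$ to (\ref{def-W}) is at most $Ce^{-\alpha j}$. The integral therefore converges absolutely and uniformly. Inserting continuous cutoffs in $(\xi|\eta)_x$, we see that $W$ is a uniform limit of fields, and so is a field.

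By (\ref{theta-nu}), we may also write
$$W_\xi=\int\nabla\Big(\frac{k_\eta}{k_\xi}\Big)\,\theta_o(\xi,\eta)\,\dd\nu_o(\eta),$$
with locally uniform convergence. Thus $W$ is closed. It is solenoidal because $k_\xi^2\nabla(k_\eta/k_\xi)=k_\xi\nabla k_\eta-k_\eta\nabla k_\xi$ has zero divergence.

Finally, the symmetry of $\theta$ gives
$$\langle W,\nabla\tau\rangle_m=\int_M\iint|q(x,\xi)-q(x,\eta)|^2\,\theta_x(\xi,\eta)\,\dd\nu_x(\xi)\,\dd\nu_x(\eta)\,\dd v_g(x).$$
If this vanished, $q$ would not depend on $\xi$. It would then descend to a vector field on $M$ with ${\rm div}\,q+|q|^2=-\lambda_0<0$. Integration over $M$ rules this out. \hfill$\square$

\medskip
For a closed field $Y$, put $\ell(Y)=\int\langle Y,\nabla b\rangle\,\dd\mu$. In particular,
$$\ell(\nabla b)=1,\qquad\ell(\nabla\tau)=h_*.$$

\begin{proposition}\label{prop-corrector}
One has $0<\sigma\leq1$. For every closed field $Y$,
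\begin{equation}\label{cell}
\langle W,Y\rangle_m=\sigma\,\ell(Y)\,\|W\|_m,\qquad\inf_\chi\|Y+\nabla\chi\|_m=\sigma\,|\ell(Y)|,
\end{equation}
where $\chi$ runs over the correctors. In particular, $\Cg=\pi^2\sigma^2h_*^2>0$.
\end{proposition}

{\it Proof.} Let $\mathcal G$ be the closure in $L^2(m)$ of the gradients of correctors. We claim that
\begin{equation}\label{one-class}
Y-\ell(Y)\nabla b\in\mathcal G.
\end{equation}
Write $Y_\xi=\nabla\psi_\xi$. For $S>0$, the function
$$\chi_S(x,\xi)=\frac1S\int_0^S\big(\psi_\xi(\Phi^\xi_sx)-\psi_\xi(x)\big)\,\dd s$$
depends only on $Y$ and is a corrector. By (\ref{contract}),
$$Y+\nabla\chi_S=a_S\nabla b+O(1/S),\qquad a_S(x,\xi)=\frac1S\int_0^S\langle Y,\nabla b\rangle(\Phi_s^\xi x,\xi)\,\dd s.$$
Birkhoff's theorem gives $a_S\to\ell(Y)$ at $\mu$-almost every point. Rays ending at $\xi$ are asymptotic up to a time shift, so this convergence depends only on $\xi$. By (P4) it holds $m$-almost everywhere. Dominated convergence proves (\ref{one-class}).

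Let $Z=\langle W,\nabla b\rangle_m$. Since $W\perp\mathcal G$ by (\ref{orth}), we have $\langle W,Y\rangle_m=\ell(Y)Z$. The choice $Y=\nabla\tau$ shows that $Z>0$. Hence $\sigma=Z/\|W\|_m\in(0,1]$, and the first identity in (\ref{cell}) follows.

The choice $Y=W$ gives $\ell(W)=\|W\|_m/\sigma$. Applying (\ref{one-class}) to $Y$ and to $W$, we find that $Y-\frac{\ell(Y)}{\ell(W)}W\in\mathcal G$. The distance from $Y$ to $\mathcal G$ is therefore $|\ell(Y)|\,\|W\|_m/\ell(W)=\sigma|\ell(Y)|$. The formula for $\Cg$ follows from the first identity with $Y=\nabla\tau=-2q$. \hfill$\square$

\subsection{The lower estimate}
On an interval, the first eigenvalue is bounded below by means of a solution of the Riccati equation $H'=\beta(1+H^2)$. The following proposition transfers this argument to $\X$.

\begin{proposition}\label{prop-riccati}
Let $Y=\nabla b$ or $Y=\nabla\tau$, and let $\beta>0$, $T_j\to\infty$ and $\xi_j\in\partial\X$. Let $0\leq f_j\in\Lip(\X)$ satisfy $\|f_j\|_2=1$ and $T_j^2\E(f_j)\to\epsilon_0<\infty$. Suppose that $u_j$ are uniformly bounded Lipschitz functions for which
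$$r_j:=f_j\nabla u_j-\frac{\beta}{T_j}(1+u_j^2)f_jY_{\xi_j}$$
satisfies $\|r_j\|_2\to0$ and $T_j\int f_j|r_j|\to0$. Then $\epsilon_0\geq\beta^2\sigma^2\ell(Y)^2$.
\end{proposition}

{\it Proof.} We omit the indices $j$ and $\xi_j$. Testing ${\rm div}(k^2W)=0$ with $uf^2/k^2$ gives
$$\int f^2\langle W,\nabla u\rangle=-2\int uf\,\langle W,\nabla f-fq\rangle.$$
Multiply by $T$, and use (\ref{ground}) and the Cauchy--Schwarz inequality:
\begin{equation}\label{flux}
\beta\int(1+u^2)f^2\langle W,Y\rangle\leq2\,\big(T^2\E(f)\big)^{1/2}\Big(\int u^2f^2|W|^2\Big)^{1/2}+o(1).
\end{equation}
We have $\E(uf)^{1/2}\leq\|u\|_\infty\E(f)^{1/2}+\|f\nabla u\|_2\to0$. Thus Proposition \ref{prop-equi} applies to both $f$ and $uf$. Along a subsequence, $\int u^2f^2$ tends to some $z\geq0$, and (\ref{flux}) becomes
$$\beta(1+z)\langle W,Y\rangle_m\leq2\sqrt{\epsilon_0z}\,\|W\|_m\leq(1+z)\sqrt{\epsilon_0}\,\|W\|_m.$$
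The conclusion follows from (\ref{cell}). \hfill$\square$

\medskip
Given $0<\beta<\pi$, choose $\delta>0$ with $\beta(1+2\delta)<\pi$. Fix $H\in C^1(\mathbb R)$, constant near each of $\pm\infty$, such that
\begin{equation}\label{def-H}
H(s)=\tan\big(\beta(s-\tfrac12)\big)\quad{\rm on}\ I=[-\delta,1+\delta].
\end{equation}
Then $H'=\beta(1+H^2)$ on $I$. We state the lower estimate in a form which also serves in Section \ref{sec-sausage}.

\begin{proposition}\label{prop-lower}
For every $c_0<\Cg$ and $C_0>0$ there is $T_0$ with the following property. Let $T\geq T_0$, and let $\Omega,\mathcal V\subset\X$ be open sets such that
\begin{itemize}
\item[(a)] $|U\cap\Omega|\leq e^T$ for every component $U$ of $\{x:d(x,\mathcal V)<2\}$;
\item[(b)] $\int_{\X\setminus\mathcal V}f^2\leq C_0\,\E(f)$ for every $f\in\Lip(\Omega)$.
\end{itemize}
Then $\lambda_1(\Omega)\geq\lambda_0+c_0/T^2$.
\end{proposition}

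{\it Proof.} Suppose that there is a sequence of counterexamples with $T\to\infty$. For each of them, choose a smooth relatively compact open subset of $\Omega$ whose first eigenvalue is still below $\lambda_0+c_0/T^2$. Let $f\geq0$ be a corresponding normalized eigenfunction, extended by zero. Then $f\in\Lip(\Omega)$, and along a subsequence $T^2\E(f)\to\epsilon_0\leq c_0$.

For a component $U$ as in (a), put $w_U=\int_Uf^2$. Only finitely many of these numbers are nonzero, since every point of $U$ lies in a ball of radius $2$ contained in $U$. Let $\zeta=(1-d(\cdot,\mathcal V))_+$. On each $U$ with $w_U>0$, define
$$s=\frac1T\ln\frac{w_U}{f^2}\in(-\infty,+\infty],\qquad u=\zeta H(s).$$
Set $u=0$ elsewhere. Since $H$ is constant near $+\infty$ and $\zeta$ vanishes near $\partial U$, the function $u$ is Lipschitz. It is bounded by $\|H\|_\infty$.

We first show that the set $\mathcal B=(\X\setminus\mathcal V)\cup\{x\in\mathcal V:f(x)>0,\ s(x)\notin I\}$ satisfies
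\begin{equation}\label{bad}
\int_{\mathcal B}f^2\longrightarrow0.
\end{equation}
By (b), $\int_{\X\setminus\mathcal V}f^2=O(T^{-2})$. If $x\in\mathcal V\cap U$, then $B_1(x)\subset U$, and (\ref{meanvalue}) gives $s(x)\geq-C/T>-\delta$ for large $T$. Finally, by (a),
$$\int_{\{s>1+\delta\}}f^2\leq\sum_Uw_U\,e^{-(1+\delta)T}|U\cap\Omega|\leq e^{-\delta T}.$$
This proves (\ref{bad}).

Fix any $\xi$. Where $s$ is defined and finite, $Tf\nabla s=f\nabla\tau_\xi-2(\nabla f-fq_\xi)$. Moreover, $\zeta=1$ on $\mathcal V$. Hence the remainder $r$ in Proposition \ref{prop-riccati}, for $Y=\nabla\tau$, satisfies
$$|r|\leq C\Big(f\,{\bf 1}_{\X\setminus\mathcal V}+\frac1T|\nabla f-fq_\xi|+\frac1Tf\,{\bf 1}_{\mathcal B}\Big).$$
Therefore $\|r\|_2\to0$ and $T\int f|r|\leq C/T+C\int_{\mathcal B}f^2\to0$. That proposition gives $c_0\geq\epsilon_0\geq\beta^2\sigma^2h_*^2$. Letting $\beta\to\pi$, we obtain $c_0\geq\Cg$, a contradiction. \hfill$\square$

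\medskip
Taking $\mathcal V=\Omega$ and $T=\ln V$, we conclude that
\begin{equation}\label{liminf}
\liminf_{V\to\infty}\,(\Lambda(V)-\lambda_0)\ln^2V\geq\Cg.
\end{equation}

\subsection{The upper estimate}
Fix $\xi\in\partial\X$ and omit it from the notation.

\begin{proposition}\label{prop-upper}
Let $\psi=b$ or $\psi=\tau$, and put $K_T=\{x\in\mathcal C_2:\psi(x)\leq T\}$. For every $\varepsilon>0$ and all large $T$, there is a nonzero $f\in\Lip(\X)$, supported in $K_T$, with
$$\E(f)\leq\frac{\pi^2\sigma^2\ell(\nabla\psi)^2+\varepsilon}{T^2}\int f^2.$$
If $\psi=\tau$, then for each $a>0$ and all large $T$ the $a$-neighborhood of $K_T$ has volume at most $C_aTe^T$.
\end{proposition}

{\it Proof.} Fix a corrector $\chi$, and put $\widehat\psi=\psi+\chi(\cdot,\xi)$ and $Y=\nabla\psi+\nabla\chi$. By (\ref{linear}),
\begin{equation}\label{compare}
cb-C\leq\widehat\psi\leq Cb+C\quad{\rm on}\ \mathcal C_2.
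\end{equation}
On $\{b\geq0\}$, let $\omega=\min\{1,(2-d(o,P(\cdot)))_+\}$. This function equals $1$ on $\mathcal C_1$, vanishes outside $\mathcal C_2$, and satisfies $|\nabla\omega|\leq e^{-\kappa b}$. In the rest of the proof, integrals involving $\omega$ are taken over $\mathcal C_2$.

Let $\rho_T$ be the image of $T^{-1}\omega^2k^2\,\dd v_g$ under $\widehat\psi/T$. By Proposition \ref{prop-cone} and (\ref{compare}), these measures are uniformly bounded on compact subsets of $(0,\infty)$. They also give mass at least $c$ to one fixed compact subinterval, as the region $\mathcal C_1\cap\{T\leq b\leq2T\}$ shows. Every sequence $T\to\infty$ thus has a subsequence along which $\rho_T$ converges vaguely on $(0,\infty)$ to some $\rho\neq0$. We work along such a subsequence.

For $F\in C_c^\infty(0,\infty)$, let $f_T=T^{-1/2}k\,\omega F(\widehat\psi/T)$ on $\mathcal C_2$, and let $f_T=0$ elsewhere. For large $T$, one has $cT\leq b\leq CT$ on its support. Hence $f_T\in\Lip(\X)$, and $|\nabla\omega|$ is exponentially small in $T$ on this support. By (\ref{ground}) and Proposition \ref{prop-cone},
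\begin{equation}\label{energy}
T^2\E(f_T)=\frac1T\int F'(\widehat\psi/T)^2\,|Y|^2\,\omega^2k^2+o(1).
\end{equation}
In particular $\E(f_T)\to0$, and Proposition \ref{prop-equi} applies to $f_T$. Every function in $C_c^\infty(0,\infty)$ is a difference of two squares of such functions. Consequently,
\begin{equation}\label{two-scale}
\frac1T\int F(\widehat\psi/T)\,\Psi\,\omega^2k^2\longrightarrow\int\Psi\,\dd m\int F\,\dd\rho
\end{equation}
for all $F\in C_c^\infty(0,\infty)$ and $\Psi\in C(SM)$.

To identify $\rho$, test ${\rm div}(k^2W)=0$ with $\omega^2F(\widehat\psi/T)$. The term containing $\nabla\omega$ tends to zero, so (\ref{two-scale}) gives
$$\langle W,Y\rangle_m\int F'\,\dd\rho=0.$$
By (\ref{orth}) and (\ref{cell}), $\langle W,Y\rangle_m=\langle W,\nabla\psi\rangle_m\neq0$. Thus $\rho$ is a positive multiple of Lebesgue measure. For $F\not\equiv0$, relations (\ref{energy}) and (\ref{two-scale}) now yield
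$$\frac{T^2\E(f_T)}{\int f_T^2}\longrightarrow\|\nabla\psi+\nabla\chi\|_m^2\,\frac{\int_0^\infty F'(s)^2\,\dd s}{\int_0^\infty F(s)^2\,\dd s}.$$
The limit does not depend on the subsequence, so it holds as $T\to\infty$.

Choose $\chi$ almost optimal in (\ref{cell}), and choose $F\in C_c^\infty(0,1)$ with Rayleigh quotient close to $\pi^2$. Since $\chi$ is bounded, $f_T$ is supported in $K_T$ for large $T$. This proves the first assertion.

Now let $\psi=\tau$. Apart from a bounded set independent of $T$, the $a$-neighborhood of $K_T$ lies in $\mathcal C_{2+a}\cap\{b\leq CT\}$. On this neighborhood $k^2\geq c_ae^{-T}$, because $q$ is bounded. Proposition \ref{prop-cone} gives the volume bound. \hfill$\square$

\medskip
Take $\psi=\tau$, choose $T$ with $C_1Te^T=V$, and let $\Omega$ be the open $1$-neighborhood of $K_T$. Since $T\sim\ln V$, we get $\limsup_{V\to\infty}(\Lambda(V)-\lambda_0)\ln^2V\leq\Cg$. Together with (\ref{liminf}), this proves the expansion of $\Lambda$.

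\subsection{Inequality (\ref{rigid}) and its equality case}\label{sub-equality}
We already know that $\Cg>0$. By the Cauchy--Schwarz inequality and (\ref{q-norm}),
$$\Cg\leq4\pi^2\|q\|_m^2=4\pi^2\lambda_0.$$

Assume that equality holds. Since $q$ and $W$ are continuous and $m$ has full support, $q$ is a constant multiple of $W$. So $q$ is solenoidal, and (\ref{q-norm}) gives $|q|^2\equiv\lambda_0$.

Thus $\ln k_\xi$ has a gradient of constant length. Its gradient lines are geodesics, and $k_\xi\to\infty$ along each of them. On the other hand, (\ref{linear}) and the boundedness of $q$ show that $k_\xi\to0$ along every ray whose endpoint differs from $\xi$. All the gradient lines therefore end at $\xi$, that is, $q=-\sqrt{\lambda_0}\,\nabla b$. The equation ${\rm div}\,q+|q|^2=-\lambda_0$ now reads
$$\Delta b_\xi=2\sqrt{\lambda_0}\qquad\text{for all }\xi\in\partial\X.$$
If $n=2$, the Riccati equation shows that the curvature is $-4\lambda_0$. If $n\geq3$, we use the following theorem, which combines \cite{FL}, \cite{BFL} and \cite{BCG}: a closed negatively curved manifold whose horospheres all have the same constant mean curvature is locally symmetric.

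Conversely, on a negatively curved symmetric space one has $\Delta b_\xi=h$, $\lambda_0=h^2/4$ and $k_\xi=e^{-hb_\xi/2}$. Hence $h_*=h$, and $\nabla b$ is solenoidal. By (\ref{orth}) and (\ref{cell}),
$$\sigma=\inf_\chi\|\nabla b+\nabla\chi\|_m=1.$$
It follows that $\Cg=\pi^2h^2=4\pi^2\lambda_0$. \hfill$\square$

\section{Proof of Theorem \ref{thm-balls}}\label{sec-balls}

The relations $0<\sigma\leq1$ and $\Cg=\pi^2\sigma^2h_*^2$ were obtained in Proposition \ref{prop-corrector}.

\subsection{Proof of (i)}
Every point is within distance $D$ of $\Gamma o$, so by domain monotonicity it suffices to treat $x=o$. For $\psi=b$, the set $K_T$ lies in $B_{T+3}(o)$. The upper estimate therefore follows from Proposition \ref{prop-upper}.

For the lower estimate, let $f_r\geq0$ be the normalized first eigenfunction of $B_r(o)$. Take a sequence $r\to\infty$ along which $r^2\E(f_r)$ converges to its lower limit $\epsilon_0$. Let $\beta,\delta,H$ be as in (\ref{def-H}).

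If $b_\xi(x)<-\delta r$, then $(x|\xi)_o=\frac12(d(o,x)-b_\xi(x))>\delta r$. For fixed $x$, any two such points $\xi$ have Gromov product at least $\delta r-C$ at $o$. Since $\nu_o$ has no atoms,
$$\sup_{x\in\X}\nu_o\big(\{\xi:b_\xi(x)<-\delta r\}\big)\longrightarrow0.$$
By Fubini's theorem, we can choose $\xi_r$ so that $\int_{\{b_{\xi_r}<-\delta r\}}f_r^2\to0$. Also $b_{\xi_r}\leq r$ on $B_r(o)$.

Apply Proposition \ref{prop-riccati} with $T=r$, $Y=\nabla b$ and $u=H(b_{\xi_r}/r)$. The remainder is bounded by $Cr^{-1}f_r{\bf 1}_{\{b_{\xi_r}<-\delta r\}}$, so the hypotheses hold. Thus $\epsilon_0\geq\beta^2\sigma^2$, and we let $\beta\to\pi$.

\subsection{Proof of (ii)}
By Manning's theorem \cite{Manning}, $r^{-1}\ln|B_r(x)|\to h$, and $h$ is the topological entropy of the geodesic flow. The value of the limit follows from (i) and Theorem \ref{thm-FK}. The variational principle gives $h_*\leq h$, with equality precisely when $\mu$ has maximal entropy.

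It remains to construct a surface with $h_*<h$. Fix a hyperbolic one-holed torus $\Sigma$ with geodesic boundary of length $1$, and a closed geodesic $\gamma$ in its interior. For $L>1$, take a hyperbolic surface of genus two with one geodesic boundary component of length $L$, glued from three pairs of pants whose other cuffs have length $1$. Multiply its lengths by $1/L$ and attach it to $\Sigma$.

Near the common boundary the metric is $\dd s^2+w(s)^2\,\dd t^2$, where $w(s)=\cosh s$ for $s\leq0$ and $w(s)=\cosh(Ls)$ for $s\geq0$. Smooth $w$ in a very small neighborhood of $0$, keeping $w''>0$. This gives a closed negatively curved surface $M_L$. It contains a fixed hyperbolic pair of pants scaled by $1/L$, so its topological entropy is at least $cL$.

On the other hand, $\gamma$ has a hyperbolic neighborhood of width independent of $L$. Hence $\lambda_0$ is bounded independently of $L$. The local gradient estimate for positive solutions of $\Delta k=-\lambda_0k$ then gives $|q|\leq C$ along $\gamma$, with $C$ independent of $L$.

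If $h_*=h$, the H\"older potentials $\varphi$ and $-h$ have the same equilibrium state and the same pressure. They then have the same integrals over closed orbits, see \cite{FH}. Averaging over $\gamma$ gives $h\leq2C$, which is false for large $L$.

\subsection{Proof of (iii)}
The locally symmetric case was treated in \S\ref{sub-equality}. Let $n=2$ and $\sigma=1$; we show that the curvature $K$ is constant.

Equality in the Cauchy--Schwarz inequality shows that $\nabla b$ is a multiple of $W$, and so is solenoidal. Equivalently,
$$U:=\Delta b=2\langle q,{\sf v}\rangle.$$
Thus $\Phi_s^\xi$ preserves $k_\xi^2\,\dd v_g$, and $m$ is invariant under the geodesic flow. The conditional measures of $m$ on weak stable leaves are absolutely continuous. By uniqueness of the Sinai--Ruelle--Bowen measure of the reversed flow, see \cite{FH}, $m$ is the normalized Liouville measure.

Write $g=e^{2\phi}g_0$, where $g_0$ has curvature $-1$, and let $A$ and $A_0$ be the areas of $(M,g)$ and $(M,g_0)$. By the Riccati equation, $U^2+K$ is the derivative of $U$ along the geodesic flow. The Gauss--Bonnet theorem then gives $\int U^2\,\dd m=A_0/A$. Hence, by (\ref{q-norm}),
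\begin{equation}\label{surface}
4\lambda_0=4\|q\|_m^2\geq4\int\langle q,{\sf v}\rangle^2\,\dd m=\frac{A_0}{A}.
\end{equation}

Now choose $f_j\in\Lip(\X)$, normalized in $L^2(g_0)$, whose Dirichlet energies tend to $1/4$. These energies are conformally invariant. Proposition \ref{prop-equi}, applied to $g_0$ and $\Psi=e^{2\phi}$, shows that $\int f_j^2\,\dd v_g\to A/A_0$. Therefore $4\lambda_0\leq A_0/A$.

Equality thus holds in (\ref{surface}), so $q=\frac12U{\sf v}$. This means that $k_\xi$ is a function of $b_\xi$, and therefore $U$ is constant along stable horocycles. These are dense in $SM$. Hence $U$ is constant, and so is $K=-U^2$. \hfill$\square$

\section{Proof of Theorem \ref{thm-sausage}}\label{sec-sausage}

Put $Q_t=\mathbb E_x^t[e^{-\varrho|S_t^a|}]$. Let $p_t^\Omega$ denote the Dirichlet heat kernel of an open set $\Omega$, extended by zero.

\subsection{The lower estimate}
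Fix $\varepsilon>0$ and define $T$ by $Te^T=t/\ln^3t$, so that $T\sim\ln t$. By Proposition \ref{prop-upper} with $\psi=\tau$, the $1$-neighborhood of $K_T$ contains a smooth bounded open set $\Omega$ with
$$\lambda_1(\Omega)\leq\lambda_0+\frac{\Cg+\varepsilon}{T^2}.$$
Let $f\geq0$ be a normalized first eigenfunction of $\Omega$, with maximum at $y$. By (\ref{meanvalue}),
$$\int_{B_1(y)}f\geq cf(y)\geq c\,|\Omega|^{-1/2}.$$
After translating $\Omega$ by an element of $\Gamma$, we may assume that $d(x,y)\leq D$.

Put $\Omega'=\Omega\cup B_{D+2}(x)$ and $w=p_1^{\Omega'}(x,\cdot)$. Then $w\geq c$ on $B_1(y)$, with $c$ independent of $t$. The semigroup property, domain monotonicity and the spectral theorem give
$$p_t^{\Omega'}(x,x)\geq\iint p^\Omega_{t-2}(z,z')w(z)w(z')\geq e^{-(t-2)\lambda_1(\Omega)}\Big(\int wf\Big)^2\geq\frac{c\,e^{-t\lambda_1(\Omega)}}{|\Omega|}.$$
The bridge stays in $\Omega'$ with probability $p_t^{\Omega'}(x,x)/p_t(x,x)$. In that event $|S_t^a|\leq CTe^T=o(t/\ln^2t)$. Using (P5), we obtain
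$$\liminf_{t\to\infty}\frac{\ln^2t}{t}\ln Q_t\geq-\Cg-\varepsilon.$$

\subsection{The upper estimate}
Let $\mathcal P$ be a Poisson process on $\X$ with intensity $\varrho\,\dd v_g$, and let $\mathcal O$ be the union of the closed $a$-balls centered at its points. By Fubini's theorem,
\begin{equation}\label{poisson}
p_t(x,x)\,Q_t=\mathbb E_{\mathcal P}\big[p_t^{\X\setminus\mathcal O}(x,x)\big].
\end{equation}
Let $B=B_{Lt}(x)$ and $\Omega=B\setminus\mathcal O$. On a Cartan--Hadamard manifold one has $p_s(x,y)\leq(4\pi s)^{-n/2}e^{-d(x,y)^2/4s}$, see \cite{DGM}. By the maximum principle, we may therefore fix $L$ so that, for large $t$,
\begin{equation}\label{exit}
p_t^{\X\setminus\mathcal O}(x,x)-p_t^\Omega(x,x)\leq p_t(x,x)-p_t^B(x,x)\leq e^{-(\lambda_0+1)t}.
\end{equation}
We shall apply Proposition \ref{prop-lower} to $\Omega$, with
$$\mathcal V=\{y:d(y,\mathcal P)>R\},\qquad T=(1+\varepsilon)\ln t.$$
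Here $\varepsilon>0$, and $R>a+D+1$ is a constant to be chosen.

\textit{Condition} (b). Let $f\in\Lip(\Omega)$ and $z\in\mathcal P$. The function $f/k_\xi$ vanishes on $B_a(z)$, and $k_\xi\asymp k_\xi(z)$ on $B_{R+1}(z)$. The Poincar\'e inequality thus gives
$$\int_{B_{R+1}(z)}f^2\leq C_{R,a}\int_{B_{R+1}(z)}k_\xi^2\,|\nabla(f/k_\xi)|^2.$$
Sum over a maximal $1$-separated subset of $\mathcal P$. The corresponding balls cover $\X\setminus\mathcal V$ with bounded overlap. By (\ref{ground}), condition (b) holds with a constant independent of $\mathcal P$ and $t$.

\textit{Condition} (a). Suppose that a component $U$ of $\{d(\cdot,\mathcal V)<2\}$ meets $B$ and has volume greater than $t^{1+\varepsilon}$. Take a maximal $2R$-separated subset $\{y_i\}$ of $U\cap\mathcal V$. The balls $B_{2R+2}(y_i)$ cover $U$. Hence there are at least $l=\lfloor c_Rt^{1+\varepsilon}\rfloor$ points $y_i$, and the graph joining those at distance less than $4R+4$ is connected.

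Select a connected subset of $l$ points, one of which is within distance $2R+2$ of $B$. Replace each of them by a point $z_i\in\Gamma o$ at distance at most $D$. The balls $B_{R-D}(z_i)$ are disjoint and contain no point of $\mathcal P$. Moreover, the $z_i$ form a connected set in the graph on $\Gamma o$ which joins points at distance at most $4R+4+2D$.

This graph has degree at most $e^{CR}$, with $C$ independent of $R$. A given vertex therefore belongs to at most $e^{(CR+1)l}$ connected sets of $l$ vertices. There are at most $e^{C't}$ choices for the vertex near $B$. By volume comparison, $|B_{R-D}(z_i)|\geq\omega_n(R-D)^n$, where $\omega_n$ is the volume of the Euclidean unit ball. The probability that (a) fails is thus at most
$$\exp\big(C't+(CR+1)l-\varrho\,\omega_n(R-D)^n\,l\big).$$
Since $n\geq2$, we can fix $R$ with $\varrho\,\omega_n(R-D)^n\geq CR+2$. The probability is then at most $e^{-t}$ for large $t$.

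Let $c_0<\Cg$. Outside this exceptional event, Proposition \ref{prop-lower} and the spectral theorem give
$$p_t^\Omega(x,x)\leq p_1(x,x)\,e^{-(t-1)(\lambda_0+c_0/T^2)}.$$
On the exceptional event we use $p_t^\Omega\leq p_t$. Combining these bounds with (\ref{poisson}), (\ref{exit}) and (P5), we find that
$$Q_t\leq Ct^{3/2}\big(e^{-c_0t/T^2}+e^{-t}\big).$$
Hence $\limsup_{t\to\infty}\frac{\ln^2t}{t}\ln Q_t\leq-c_0/(1+\varepsilon)^2$. Letting $c_0\to\Cg$ and $\varepsilon\to0$ in the two estimates completes the proof. \hfill$\square$

\end{document}
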